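\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,parskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Cr}{\mathcal{C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\begin{document}
\title{On the Bloch radius of branched coverings\\ in several complex variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize Keywords: Bloch theorem, branched covering, inverse branch, islands theorem, volume of a divisor.
AMS classification numbers: 32H30, 32H50, 32U15, 30C25.}

\begin{abstract}
We prove that every nonconstant holomorphic self-map of $\PP^k$ has an inverse branch on a ball of radius $\arcsin(1/\sqrt{2k+2})$. No bound on the degree or the distortion is required, and the order in $k$ is best possible. This follows from a sharp volume inequality which holds for all finite coverings of $\PP^k$. We also obtain a local version, an analog of the five islands theorem with a sharp constant, and an inequality of Ahlfors type for holomorphic maps from a ball to $\PP^k$.
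\end{abstract}

\section{Introduction}

Let $\PP^k$ be the complex projective space with the Fubini--Study distance, $\cos\dist([Z],[Z'])=|\langle Z,Z'\rangle|/(|Z||Z'|)$. We identify $\CC^k$ with $\{Z_0\ne0\}$ by $w_j=Z_j/Z_0$ and put
$$
dd^c=\tfrac{i}{\pi}\partial\bar\partial,\qquad \omega=\tfrac12dd^c\log(1+|w|^2),\qquad \beta=\tfrac12dd^c|w|^2 .
$$
Then $\omega^k$ gives mass one to $\PP^k$, and $\beta^k$ gives mass one to the unit ball $\mathbb B$ of $\CC^k$.

Consider a holomorphic map $f:X\to\PP^k$ with $\dim X=k$. Let $\Cr$ be the set of points where $f$ is not locally biholomorphic. An \emph{inverse branch} on an open ball $B$ is a holomorphic map $g:B\to X\setminus\Cr$ with $f\circ g=\mathrm{id}$. For $x\notin\Cr$ let $\delta(x)$ be the largest $r\le\pi/2$ such that $B(f(x),r)$ carries an inverse branch with $g(f(x))=x$. On $\Cr$ we put $\delta=0$. The \emph{Bloch radius} of $f$ is
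$$
b(f)=\sup_{x\in X}\delta(x).
$$
Using Euclidean balls of $\CC^k$ instead, we get a function $\delta_0$ on $f^{-1}(\CC^k)$.

Baranov, Kayumov and Nasyrov \cite{BKN} showed that a finite Blaschke product of any degree has an inverse branch on a disk of radius $1/2$. They deduced a universal lower bound for its Bloch seminorm, and the sharp bound $2/e$ was recently found in \cite{BDKN}. For nonconstant meromorphic functions in the plane, Pommerenke's estimate \cite{Pom} gives $\sin^2b(f)\ge1/4$, and Bonk and Eremenko \cite{BE} obtained the sharp value $1/3$.

For $k\ge2$ Bloch's theorem fails. Its classical substitutes assume a bound on the distortion \cite{Wu}, \cite{CG} or on the Bloch norm \cite{Liu}, and their constants depend on that bound. The result of \cite{BKN} suggests that finiteness of the covering might replace such assumptions.

{\bf Problem.} {\it Does the Bloch radius of nonconstant holomorphic maps $f:\PP^k\to\PP^k$ have a positive lower bound depending only on $k$? If so, what is its size?}

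Two examples show what can go wrong for $k\ge2$. First, there is no topological reason for such a bound (compare \cite{Er}). Indeed, compose the squaring map with a diffeomorphism which makes a coordinate hyperplane $\varepsilon$-dense. Second, there is no such bound for transcendental maps. Let $\Phi$ map $\CC^2$ biholomorphically onto a basin of attraction of a H\'enon map. The closure of the basin meets the line at infinity in one point. Hence the image of $\varepsilon\Phi$ shrinks to a line, and $b(\varepsilon\Phi)\to0$ as $\varepsilon\to0$. Nevertheless, the Problem has a positive answer.

\begin{theorem}\label{Bloch}
Let $f:\PP^k\to\PP^k$ be a holomorphic map of algebraic degree $d\ge2$. Then
$$
\sin^2b(f)\ge\frac{d}{2(k+1)(d-1)}>\frac1{2k+2}.
$$
On the other hand, $\sin^2b(f)=1/(k+1)$ for the power map $[z_0^d:\ldots:z_k^d]$.
\end{theorem}

So the estimate is exact for $d=2$ in every dimension, and the best universal radius has order $k^{-1/2}$. Theorem~\ref{Bloch} comes from an inequality which also counts the sheets and applies to every algebraic function of $k$ variables. It involves the following notions.

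{\bf Definition 1.} {\it A finite covering is a finite surjective morphism $f:X\to\PP^k$, where $X$ is a normal irreducible projective variety. Its number of sheets is denoted by $D$.}

By purity of the branch locus, $\Cr$ is then a union of irreducible hypersurfaces $\Cr_i$. Let $e_i\ge2$ be the ramification index along $\Cr_i$, and put $E=\sum e_i\Cr_i$ and $H=f^*\mathcal O(1)$.

{\bf Definition 2.} {\it Let $V(m,q)$ be the space of holomorphic sections of $mH$ which vanish to order at least $qe_i$ along every $\Cr_i$. For $0<t<1$ put
$$
v(t)=\limsup_{m\to\infty}\frac{k!}{m^k}\dim V(m,\lceil tm\rceil).
$$
We define $V_0(m,q)$ and $v_0(t)$ in the same way, using only those $\Cr_i$ which meet $f^{-1}(\CC^k)$.}

Thus $v(t)$ is the volume of the divisor $H-tE$. It is an algebraic quantity and involves no metric.

\begin{theorem}\label{Main}
For every finite covering $f:X\to\PP^k$ and every $0<r<\pi/2$,
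\begin{equation}\label{main}
\int_{\{\delta\ge r\}}f^*\omega^k\ \ge\ v(\sin^2r).
\end{equation}
For the power maps, equality holds for all $r$.
\end{theorem}

\begin{corollary}\label{Fano}
Suppose that $X$ is smooth and $-K_X$ is pseudoeffective; for instance, $X$ is a Fano, Calabi--Yau or abelian variety. Then for every finite covering $f:X\to\PP^k$ and $\sin^2r<1/(2k+2)$,
$$
\frac1D\int_{\{\delta\ge r\}}f^*\omega^k\ \ge\ \big(1-(2k+2)\sin^2r\big)^k .
$$
\end{corollary}

\begin{corollary}\label{Dyn}
Let $f$ be as in Theorem~\ref{Bloch} and $\sin^2r<1/(2k+2)$. There is a ball of radius $r$ on which, for all $n$ simultaneously, the iterate $f^n$ has at least $(1-(2k+2)\sin^2r)^kd^{kn}$ inverse branches.
\end{corollary}

The closest earlier results that we know are of two kinds. Briend and Duval \cite{BD} and Dinh and Sibony \cite{DS} construct inverse branches of iterates by counting ramification over lines; their radii depend on the map and on the center. Glazyrin, Karasev and Polyanskii \cite{GKP}, following Ortega-Moreno \cite{OM}, proved that some point of $\PP^k$ lies at distance at least $\arcsin(1/\sqrt n)$ from any given hypersurface of degree $n$. This ``plank theorem'' corresponds to the case of cyclic coverings in Theorem~\ref{Main} (see Remark~\ref{rem1}).

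The next theorem finds a one-sheeted ball inside any prescribed ball, as is done in \cite{BKN} for the unit disk. A polynomial map of $\CC^k$ is called \emph{regular} if it is nonconstant and extends holomorphically to $\PP^k$.

\begin{theorem}\label{Local}
For every finite covering $f$ and every $0<r<1$,
\begin{equation}\label{local}
\int_{\{|f|\le1,\ \delta_0\ge r\}}f^*\beta^k\ \ge\ v_0(r^2).
\end{equation}
If $f$ is a nonconstant holomorphic self-map of $\PP^k$, then every Euclidean ball of radius $R$ in $\CC^k$ contains a ball of radius $R/(1+\sqrt{2k+2})$ on which $f$ has an inverse branch. For regular polynomial maps the radius can be taken to be $R/(1+\sqrt{2k})$, and no radius larger than $R/(1+\sqrt k)$ works for all of them.
\end{theorem}

One can also prescribe the centers, as in the five islands theorem of Ahlfors \cite{Ahl35}. The \emph{Waldschmidt constant} $\Omega(S)$ of a finite set $S\subset\PP^k$ is the infimum of $(\deg P)/q$ over all $q\ge1$ and all nonzero forms $P$ vanishing to order at least $q$ at each point of $S$.

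\begin{theorem}\label{Islands}
Suppose that $\Omega(S)>2k+2$. Then there is $\varepsilon>0$ such that every covering as in Corollary~\ref{Fano} has an inverse branch on $B(p,\varepsilon)$ for some $p\in S$. For every $k$ this fails for some set with $\Omega(S)=2k+2$.
\end{theorem}

For $k=1$ the condition says that $S$ has at least five points. In general it holds for the grid $A^k\subset\CC^k$, where $A\subset\CC$ is any set of $2k+3$ points.

Finally, the inequality of Corollary~\ref{Fano} persists for transcendental maps, with an error term which plays the role of the boundary length in Ahlfors' theory of covering surfaces. Here $\|DF\|$ is the norm of the derivative from the Euclidean to the Fubini--Study metric.

\begin{theorem}\label{Trans}
Let $F:\mathbb B\to\PP^k$ be holomorphic, with $\|DF\|\le M$ and $M\ge2$. If $0<\rho<1$ and $\sin^2r<1/(2k+2)$, then
$$
\int_{\{\delta\ge r\}}F^*\omega^k\ \ge\ \big(1-(2k+2)\sin^2r\big)^k\int_{|z|<\rho}F^*\omega^k-C\sum_{j=0}^{k-1}(\log M)^{k-j}I_j ,
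$$
where $I_j=\int_{\mathbb B}F^*\omega^j\wedge\beta^{k-j}$ and $C$ depends only on $k$ and $\rho$.
\end{theorem}

For $F:\CC^k\to\PP^k$ put $A_j(R)=R^{2j-2k}\int_{|z|<R}F^*\omega^j\wedge\beta^{k-j}$ and $M(R)=2+R\max_{|z|\le R}\|DF\|$. Applying Theorem~\ref{Trans} to $F(2Rz)$ with $\rho=1/2$, we see that $\sin^2b(F)\ge1/(2k+2)$ as soon as
$$
\liminf_{R\to\infty}\frac1{A_k(R)}\sum_{j<k}\big(\log M(2R)\big)^{k-j}A_j(2R)=0 .
$$
Growth conditions comparing $A_k$ with the lower $A_j$ are customary in equidistribution theory \cite{dT}, \cite{BS}. Ours holds, for example, if $\|DF\|$ is bounded and $\limsup R^{-2k}A_k(R)>0$.

Our main tool, Lemma~\ref{schwarz}, is a version of Ahlfors' method of supporting metrics \cite{Ahl38}. The reduction to a complex line and the comparison function in it appear, for distances to a hypersurface, in \cite{OM} and \cite{GKP}. The use of Bergman functions and envelopes with prescribed vanishing follows Berman \cite{Ber}. Ross and Witt Nystr\"om \cite{RWN} have a volume formula, similar to (\ref{main}), for neighborhoods defined by such envelopes rather than by distance.

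\section{Proofs of the main results}

We begin with three lemmas. In the first two, $\pi:Y\to\PP^k$ is a locally biholomorphic map of a complex manifold, and $\delta$, $\delta_0$ refer to $\pi$. We often use the fact that two inverse branches which agree at a point agree on every connected subset of their common domain containing that point. A function $u$ is called $\theta$-psh if it is locally the difference of a plurisubharmonic (psh) function and a potential of the form $\theta$.

\begin{lemma}\label{support}
The function $\delta$ is continuous on $Y$. Let $\delta(x)<\pi/2$, $y=\pi(x)$, and let $g$ be the branch on $B=B(y,\delta(x))$ with $g(y)=x$. Then there is $a\in\partial B$ such that $g$ does not extend as an inverse branch to a neighborhood of $a$. For $y'\in B$ on the complex line through $y$ and $a$ we have
\begin{equation}\label{supp}
\delta(g(y'))\le\dist(y',a).
\end{equation}
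The same is true for $\delta_0$ and the Euclidean distance, where $\delta_0$ is finite.
\end{lemma}

{\bf Proof.} The triangle inequality gives $\delta(g(y'))\ge\delta(x)-\dist(y,y')$. For $y'$ close to $y$ the two points can be interchanged, so $\delta$ is continuous.

In the affine chart centered at $y$, the set $B$ is a Euclidean ball. Suppose that $g$ extends to a small Euclidean ball about every point of $\partial B$. A nonempty intersection of two such balls is convex and meets $B$. So the extensions agree and give a branch on a larger ball, which is impossible. This yields $a$.

If (\ref{supp}) fails, there is a branch $g'$ on a ball $B'\ni a$ centered at $y'$, with $g'(y')=g(y')$. The line meets $B$ and $B'$ in two round disks. Their intersection is connected, contains $y'$ and accumulates at $a$. Hence $g=g'$ on it, and then on $B\cap U$ for a small Euclidean ball $U\subset B'$ about $a$. This contradicts the choice of $a$. The Euclidean case is the same. Lemma~\ref{support} is proved.

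\begin{lemma}\label{schwarz}
Let $G\subset Y$ be open and $0<t<1$.

{\rm(a)} Put $r=\arcsin\sqrt t$ and $W_t(s)=\sin^ts\,\cos^{1-t}s$. Let $u\le0$ be $\pi^*\omega$-psh on $G$. Suppose that for every $p\in(0,t)$
\begin{equation}\label{bdry}
\limsup\,(u-p\log\sin\delta)\le0
\end{equation}
along every sequence in $G\cap\{\delta\le r\}$ which leaves all compact subsets of $G$. Then
$$
u\le\log\frac{W_t(\delta)}{W_t(r)}\quad\text{on }G\cap\{\delta\le r\}.
$$
In particular, $u<0$ where $\delta<r$.

{\rm(b)} If $\pi(G)\subset\CC^k$, the same holds with $\beta$ in place of $\omega$, with $\delta_0$ in place of $\delta$ and of $\sin\delta$, and with $r=\sqrt t$, $W_t(s)=s^te^{-s^2/2}$.
\end{lemma}

{\bf Proof.} (a) Fix $r'<r$, and choose $0<p<t$ and $n>1$ with $\sin^2r'<p/n$. Then $U(s)=\sin^ps\,\cos^{n-p}s$ increases on $(0,r']$. We claim that
\begin{equation}\label{claim}
\Psi:=u-\log U(\delta)\le-\log U(r')\quad\text{on }G\cap\{\delta\le r'\}.
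\end{equation}
This is clear where $\delta=r'$. Along sequences leaving all compact subsets of $G$, condition (\ref{bdry}) gives
$$
\limsup\Psi\le-(n-p)\log\cos r'\le-\log U(r').
$$
So if (\ref{claim}) fails, the upper semicontinuous function $\Psi$ attains a finite maximum at a point $x$ with $\delta(x)<r'$.

Take $g$ and $a$ from Lemma~\ref{support}. Choose unitary coordinates in which $a=[1:0:\ldots:0]$ and the line through $a$ and $\pi(x)$ is parametrized by $y_\tau=[1:\tau:0:\ldots:0]$. Let $\pi(x)=y_{\tau_0}$, so that $|\tau_0|=\tan\delta(x)>0$. For $\tau$ near $\tau_0$, (\ref{supp}) gives $\delta(g(y_\tau))\le\arctan|\tau|<r'$. Since $U(\arctan|\tau|)=|\tau|^p(1+|\tau|^2)^{-n/2}$, we get
$$
\Psi(g(y_\tau))\ge\Big[u(g(y_\tau))+\tfrac12\log(1+|\tau|^2)\Big]-p\log|\tau|+\tfrac{n-1}2\log(1+|\tau|^2),
$$
with equality at $\tau_0$. The right side therefore has a local maximum at $\tau_0$. But its first term is subharmonic, the second is harmonic, and the third is strictly subharmonic. This contradiction proves (\ref{claim}). It remains to let $p\to t$, $n\to1$, and then $r'\to r$.

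(b) Use $U(s)=s^pe^{-ns^2/2}$ with $r'^2<p/n$, and $y_\tau=a+\tau e$ with $|e|=1$. Along sequences leaving all compact subsets, $\limsup\Psi\le nr'^2/2\le-\log U(r')$. The minorant of $\Psi(g(y_\tau))$ is now
$$
\Big[u(g(y_\tau))+\tfrac12|y_\tau|^2\Big]-p\log|\tau|+\tfrac12\big(n|\tau|^2-|y_\tau|^2\big),
$$
and we conclude as before. Lemma~\ref{schwarz} is proved.

Now let $f:X\to\PP^k$ be a finite covering, $Y=X\setminus\Cr$ and $X_0=f^{-1}(\CC^k)$. A section $s$ of $mH$ is represented on $X_0$ by the function $\sigma=s/Z_0^m$. Its pointwise norm $\|s\|=|\sigma|(1+|f|^2)^{-m/2}$ is invariant under unitary changes of coordinates in $\PP^k$.

\begin{lemma}\label{taylor}
Let $q\ge1$. If $s\in V_0(m,q)$, then there are constants $C$, $N$, depending on $s$, such that
$$
|\sigma|\le C(1+|f|)^N\min\{1,\delta_0\}^q\quad\text{on }X_0 .
$$
If $s\in V(m,q)$, then $\|s\|\le C\delta^q$ on $X$.
\end{lemma}

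{\bf Proof.} Let $\partial_j$ be the lift of $\partial/\partial w_j$ to $X_0\cap Y$. At a generic point of $\Cr_i$, the map $f$ has the form $(\zeta_1^{e_i},\zeta_2,\ldots,\zeta_k)$ in suitable local coordinates. Hence $\partial_j$ lowers the order of vanishing along $\Cr_i$ by at most $e_i$. So for $|\alpha|\le q$ the rational function $\partial^\alpha\sigma$ is holomorphic on $X_0$ outside a set of codimension two. By normality it is holomorphic on all of $X_0$. For $|\alpha|<q$ it vanishes on $\Cr\cap X_0$. Each of these functions satisfies a monic equation whose coefficients are polynomials in $f$, so it is $O((1+|f|)^N)$ for some $N$.

This proves the first estimate on $\Cr$ and where $\delta_0\ge1$. Let $0<\delta_0(x)<1$, and take $y$, $g$, $a$ from the Euclidean case of Lemma~\ref{support}. Since $f$ is proper, there are points $y_n\to a$ of the segment $[y,a)$ such that $g(y_n)$ converges. The limit lies in $\Cr$, because otherwise the local inverse of $f$ at this limit would extend $g$ across $a$. Thus all derivatives of $\sigma\circ g$ of order less than $q$ tend to zero along $y_n$. Taylor's formula on $[y_n,y]$ gives, in the limit, $|\sigma(x)|\le C(1+|y|)^N|y-a|^q$.

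For the second estimate, use one of the $k+1$ standard charts in which all coordinates of $f(x)$ have modulus at most one. The two metrics are comparable on bounded sets, so $\min\{1,\delta_0(x)\}\le C\delta(x)$. Lemma~\ref{taylor} is proved.

{\bf Proof of Theorem~\ref{Main}.} Put $t=\sin^2r$, $q=\lceil tm\rceil$, $t_m=q/m$ and $r_m=\arcsin\sqrt{t_m}$, where $m$ is so large that $q<m$.

I) Let $s\in V(m,q)$ and $\max\|s\|=1$. The function $u=\frac1m\log\|s\|$ is $f^*\omega$-psh on $Y$. For $p<t_m$, Lemma~\ref{taylor} gives $u-p\log\sin\delta\le(1-p/t_m)u+C$, and this tends to $-\infty$ at $\Cr$. By Lemma~\ref{schwarz}, applied with $G=Y$, every $s\in V(m,q)$ satisfies
\begin{equation}\label{decay}
\|s\|\le\Big(\frac{W_{t_m}(\delta)}{W_{t_m}(r_m)}\Big)^m\max_X\|s\|\quad\text{on }\{\delta\le r_m\}.
\end{equation}

II) Equip $V(m,q)$ with the norm $\|s\|_2^2=\int_X\|s\|^2f^*\omega^k$. We claim that
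\begin{equation}\label{sup}
\max_X\|s\|^2\le N_m\|s\|_2^2,\qquad N_m=\binom{m+k}{k}.
\end{equation}
Consider
$$
Q(w)=\sum_{f(x)=w}|\sigma(x)|^2 .
$$
Off the critical values, $\log Q$ is psh. It is locally bounded above, so it extends to a psh function on $\CC^k$. Suppose that $f(x)$ is not a critical value, and choose unitary coordinates with $f(x)=0$. Since $\int(1+|w|^2)^{-m}\omega^k=1/N_m$, the mean value inequality on spheres gives
$$
\|s(x)\|^2\le Q(0)\le N_m\int_{\CC^k}Q(w)(1+|w|^2)^{-m}\omega^k=N_m\|s\|_2^2 .
$$
Such points $x$ are dense, so (\ref{sup}) follows.

III) For an orthonormal basis $(s_j)$ of $V(m,q)$ put $K=\sum\|s_j\|^2$. Then $K(x)=\max\{\|s(x)\|^2:\|s\|_2=1\}$ and $\int_XKf^*\omega^k=\dim V(m,q)$. Fix $r'<r$. By (\ref{decay}) and (\ref{sup}),
$$
\frac{\dim V(m,q)}{N_m}\le\int_{\{\delta>r'\}}f^*\omega^k+D\Big(\frac{W_{t_m}(r')}{W_{t_m}(r_m)}\Big)^{2m}.
$$
The quotient in parentheses tends to $W_t(r')/W_t(r)<1$, and $N_m\sim m^k/k!$. Letting $m\to\infty$ and then $r'\uparrow r$, we obtain (\ref{main}).

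IV) For the power map, $V(m,q)$ consists of the forms of degree $dm$ divisible by $(z_0\cdots z_k)^{dq}$. Hence $v(t)=d^k(1-(k+1)t)_+^k$. Further, $\delta(x)$ is the distance from $[Z]=f(x)$ to the coordinate hyperplanes, that is,
\begin{equation}\label{power}
\sin^2\delta(x)=\min_j|Z_j|^2/|Z|^2 .
\end{equation}
Under $\omega^k$ the vector $(|Z_j|^2/|Z|^2)_j$ is uniformly distributed on the simplex. So the left side of (\ref{main}) also equals $d^k(1-(k+1)t)_+^k$. Theorem~\ref{Main} is proved.

{\bf Proof of Theorem~\ref{Bloch}.} Let $\Delta$ be the Jacobian determinant of a homogeneous lift of $f$. It has degree $(k+1)(d-1)$ and vanishes to order $e_i-1\ge e_i/2$ along $\Cr_i$. So $V(m,q)$ contains $\Delta^{2q}P$ for every form $P$ of degree $dm-2q(k+1)(d-1)$. Therefore
\begin{equation}\label{vend}
v(t)\ge d^k\Big(1-2(k+1)\frac{d-1}{d}\,t\Big)_+^k .
\end{equation}
Whenever $v(\sin^2r)>0$, Theorem~\ref{Main} gives $b(f)\ge r$. This proves the lower bound. The statement on power maps follows from (\ref{power}).

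{\bf Proof of Corollary~\ref{Fano}.} The ramification divisor $\sum(e_i-1)\Cr_i$ is linearly equivalent to $K_X+(k+1)H$, and twice this divisor is at least $E$. The volume of divisors is continuous and does not decrease when a pseudoeffective class is added \cite[\S2.2]{Laz}. Hence, for rational $t'$ with $t<t'<1/(2k+2)$,
$$
v(t)\ge\vol(H-t'E)\ge\vol\big((1-(2k+2)t')H-2t'K_X\big)\ge D\,(1-(2k+2)t')^k .
$$
Let $t'\to t$ and apply Theorem~\ref{Main}.

{\bf Proof of Corollary~\ref{Dyn}.} Let $d^{kn}\nu_n(y)$ be the number of inverse branches of $f^n$ on $B(y,r)$. Corollary~\ref{Fano}, applied to $f^n$, gives $\int\nu_n\,\omega^k\ge(1-(2k+2)\sin^2r)^k$. The map $g\mapsto f\circ g$ from branches of $f^{n+1}$ to branches of $f^n$ is at most $d^k$-to-one, so $\nu_{n+1}\le\nu_n$. Thus $\inf_n\nu_n$ satisfies the same integral inequality. It remains to take a point $y$ where this function is not less than its mean.

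{\bf Proof of Theorem~\ref{Local}.} We follow the proof of Theorem~\ref{Main} with $t=r^2$, the space $V_0(m,q)$, and the norms
$$
\|s\|=|\sigma|e^{-m|f|^2/2},\qquad \|s\|_2^2=\int_{X_0}\|s\|^2f^*\beta^k .
$$
Let $\sup\|s\|=1$ and $u=\frac1m\log\|s\|$. For $p<q/m$, Lemma~\ref{taylor} gives
$$
u-p\log\delta_0\le\Big(\frac1m-\frac pq\Big)\log|\sigma|+C\log(2+|f|)-\frac{|f|^2}2 .
$$
This tends to $-\infty$ both at $\Cr$ and as $|f|\to\infty$. So Lemma~\ref{schwarz}(b) yields the Euclidean analog of (\ref{decay}).

Now let $\|s\|_2=1$. Apply the mean value inequality at $y\in\CC^k$ to the psh function $Q(w)e^{-2m\operatorname{Re}\langle w-y,y\rangle}$, with the weight $e^{-m|w-y|^2}$. Since this weight has $\beta^k$-integral $k!/m^k$, we get $Q(y)e^{-m|y|^2}\le m^k/k!$. Moreover, $\log Q\le2m\log^+|w|+O(1)$. The maximum principle on lines through the origin then gives $Q(w)\le(m^k/k!)\,e^m|w|^{2m}$ for $|w|\ge1$.

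Consequently, $k!\,m^{-k}K\le1$ everywhere. For $r'<r$, this function tends to zero uniformly on $\{\delta_0\le r'\}$. On $\{|f|>1\}$ it is at most $(|f|^2e^{1-|f|^2})^m$, whose integral tends to zero by dominated convergence. Integrating $K$ and letting $m\to\infty$ and $r'\uparrow r$, we obtain (\ref{local}).

Suppose that $v_0(1/\nu)>0$. After a translation and dilation of the target, (\ref{local}) provides an inverse branch on a ball of radius $R_1/\sqrt\nu$ whose center is within $R_1$ of a prescribed point. Choose $R_1$ with $R_1+R_1/\sqrt\nu=R$; the radius is then $R/(1+\sqrt\nu)$. For self-maps of $\PP^k$ we can take $\nu=2k+2$, by (\ref{vend}) and $v_0\ge v$. For a regular polynomial map, the affine Jacobian has degree at most $k(d-1)$. The argument for (\ref{vend}) then gives $v_0(1/(2k))>0$.

Finally, take $f=(z_1^d,\ldots,z_k^d)$ with $d\ge2$. A ball of radius $\varrho$ carrying an inverse branch avoids the coordinate hyperplanes, so its center has norm at least $\varrho\sqrt k$. If the ball lies in $\{|w|<R\}$, then $\varrho\le R/(1+\sqrt k)$. Theorem~\ref{Local} is proved.

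{\bf Proof of Theorem~\ref{Islands}.} Fix $t$ with $1/\Omega(S)<t<1/(2k+2)$. For every covering under consideration $v(t)>0$. So there is $s\in V(m,q)$ with $t\le t_m=q/m<1$ and $\max\|s\|=1$, in the Fubini--Study norm. We have
\begin{equation}\label{unif}
\|s\|^{1/m}\le2\,\delta^{\,t}\quad\text{on }X .
\end{equation}
Where $\delta\le r_m$, this follows from (\ref{decay}), because $W_{t_m}(r_m)\ge1/\sqrt2$. Elsewhere it holds because $\delta^t\ge t^{t/2}\ge1/2$. The function
$$
u(y)=\frac1m\max_{f(x)=y}\log\|s(x)\|
$$
is $\omega$-psh on $\PP^k$, and its maximum is zero.

Suppose that $f$ has no inverse branch on $B(p,\varepsilon)$ for any $p\in S$. Then $\delta(x)\le\dist(f(x),p)+\varepsilon$ for all $x$, and (\ref{unif}) gives
$$
u(y)\le t\log(\dist(y,p)+\varepsilon)+\log2,\qquad p\in S .
$$
Assume that such coverings exist for arbitrarily small $\varepsilon$. The $\omega$-psh functions with maximum zero form a compact set in $L^1$ \cite{GZ}. Pass to a limit and choose an affine chart containing $S$. We get a psh function $U\not\equiv-\infty$ on $\CC^k$ such that $U\le\log^+|w|+C$ everywhere, and $U\le t\log|w-p|+C$ near each $p\in S$.

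The last step is Waldschmidt's argument \cite[Ch.~7]{Wal}. By the H\"ormander--Bombieri theorem \cite[\S4.4]{Hor}, for every $j\ge1$ there is an entire function $P\not\equiv0$ with
$$
\int_{\CC^k}|P|^2e^{-2jU}(1+|w|^2)^{-3k}\beta^k<\infty .
$$
Then $P$ is a polynomial of degree at most $j+3k$, and it vanishes to order greater than $jt-k$ at each point of $S$. Letting $j\to\infty$ gives $\Omega(S)\le1/t$, a contradiction.

To prove sharpness, let $A$ consist of $n$ points and put $h(w)=\prod_{a\in A}(w-a)$. The multiplicities of a nonzero polynomial $P$ at the points of $A^k$ have sum at most $n^{k-1}\deg P$ \cite{DKSS}. Together with the example $h(w_1)$, this shows that $\Omega(A^k)=n$. Now take $n=2k+2$. The critical values of $h$ are nonzero, so for generic $c_j$ the hypersurface $\sum c_jh(w_j)=0$ is smooth in $\PP^k$. The double covering branched along it is smooth and has trivial canonical bundle. All points over $A^k$ are critical, so there is no inverse branch near any point of $A^k$. Theorem~\ref{Islands} is proved.

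{\bf Proof of Theorem~\ref{Trans}.} Put
$$
t=\sin^2r,\qquad \alpha=1-(2k+2)t,\qquad \Theta=F^*\omega .
$$
Let $J$ be the product of the singular values of $DF$, so that $\Theta^k=J^2\beta^k$. We may assume $J\not\equiv0$. In an affine chart, $J=|\det F'|(1+|F|^2)^{-(k+1)/2}$. Hence $dd^c\log J=-(k+1)\Theta$ on $Y=\{J>0\}$.

Let $\mathbb B'$ and $\mathbb B''$ be the balls about the origin of radii $(1+\rho)/2$ and $(1+3\rho)/4$. Put $N=2M/(1-\rho)$ and $\mathcal J=J^2/N^{2k}\le1$.

I) There is $c\in(0,1)$, depending only on $k$, such that
\begin{equation}\label{ift}
\sin\delta\ge c\,\mathcal J\quad\text{on }\mathbb B'.
\end{equation}
Indeed, for $z\in\mathbb B'\cap Y$ the map $\phi(\zeta)=F(z+\zeta/N)$ is defined on $\mathbb B$ and $\|D\phi\|\le1$. In the affine chart centered at $F(z)$ we have $|\phi|\le\tan1$, and the singular values of $\phi'(0)$ lie between $\lambda=\sqrt{\mathcal J(z)}$ and $1$. By the Cauchy estimates, $\|\phi'(\zeta)-\phi'(0)\|\le\lambda/2$ for $|\zeta|\le c_1\lambda$. On this ball $\phi$ is biholomorphic and covers a ball of radius $c_1\lambda^2/2$ about $\phi(0)$. This gives (\ref{ift}).

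II) We use two standard facts \cite{BT}, \cite{GZ} about a smooth closed form $\theta\ge0$.
\begin{itemize}
\item The supremum $\varphi$ of all $\theta$-psh functions below a bounded continuous function $h$ on a ball is $\theta$-psh, and $(\theta+dd^c\varphi)^k=0$ on $\{\varphi<h\}$.
\item If $\varphi\le\psi$ are locally bounded $\theta$-psh functions, then $(\theta+dd^c\varphi)^k\le(\theta+dd^c\psi)^k$ on $\{\varphi=\psi\}$.
\end{itemize}
Choose a continuous function $\eta$ on $\mathbb B'$ with $\log c\le\eta\le\log N$, equal to $\log N$ on $\mathbb B''$ and to $\log c$ near $\partial\mathbb B'$. Put $\ell=t\log\mathcal J\le0$, so that $\alpha\Theta-dd^c\ell=\Theta$ on $Y$. Let $\varphi$ be the supremum of all $\alpha\Theta$-psh functions on $\mathbb B'$ below $\min\{-\ell,\eta\}$, and put $T=\alpha\Theta+dd^c\varphi$. The constant $\log c$ is one of these functions. Hence $\log c\le\varphi\le\log N$, and so $|\varphi|\le C\log M$.

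The function $u=\varphi+\ell\le0$ is $\Theta$-psh on $G=\mathbb B'\cap Y$. For $0<p<t$, (\ref{ift}) gives
$$
u-p\log\sin\delta\le\varphi-\log c+(t-p)\log\mathcal J .
$$
The right side is nonpositive near $\partial\mathbb B'$ and tends to $-\infty$ at the zeros of $J$. By Lemma~\ref{schwarz}, the set $\{\varphi=-\ell\}$ lies in $\{\delta\ge r\}$.

In $\mathbb B''$ the measure $T^k$ is carried by $\{\varphi=-\ell\}\cup\{\varphi=\log N\}$. By the second fact, $T^k\le\Theta^k$ on each of these two sets. On the second set $\mathcal J\le N^{-1/t}\le N^{-2k}$, that is, $J\le1$. Therefore
\begin{equation}\label{upper}
\int_{\mathbb B''}T^k\le\int_{\{\delta\ge r\}}\Theta^k+1 .
\end{equation}

III) Put $L=\log M$. Let $\chi$ be a smooth cutoff function in $\mathbb B''$, and let $\Gamma$ be a product of $k-1$ factors, each equal to $T$, $\Theta$ or $\beta$. Integration by parts gives the Chern--Levine--Nirenberg estimate
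\begin{equation}\label{cln}
\Big|\int\chi\,(T-\alpha\Theta)\wedge\Gamma\Big|=\Big|\int\varphi\,dd^c\chi\wedge\Gamma\Big|\le CL\int_{\operatorname{supp}\chi}\beta\wedge\Gamma .
\end{equation}
Use (\ref{cln}) on nested balls to remove the factors $T$ one at a time. By induction on $i$, every concentric ball $B\Subset\mathbb B''$ satisfies
$$
\int_BT^i\wedge\Theta^j\wedge\beta^{k-i-j}\le C\sum_{l=j}^{i+j}L^{i+j-l}I_l,\qquad i+j\le k .
$$
Now fix $\chi$ with $0\le\chi\le1$ and $\chi=1$ on $\{|z|<\rho\}$, and write
$$
T^k-(\alpha\Theta)^k=(T-\alpha\Theta)\wedge\sum_{i<k}T^i\wedge(\alpha\Theta)^{k-1-i}.
$$
The last two estimates give
$$
\int_{\mathbb B''}T^k\ge\int\chi\,T^k\ge\alpha^k\int_{|z|<\rho}\Theta^k-C\sum_{l<k}L^{k-l}I_l .
$$
We combine this with (\ref{upper}). The term $1$ is absorbed in the error, since $I_0=1$ and $L\ge\log2$. Theorem~\ref{Trans} is proved.

\begin{remark}\label{rem1}
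{\rm Let $P$ be a square-free form of degree $n\ge2$, and let $X=\{Z_{k+1}^n=P(Z)\}$ be projected to $\PP^k$. Then $\delta(x)$ is the distance from $f(x)$ to $\{P=0\}$, and $v(t)=n(1-nt)_+^k$. So Theorem~\ref{Main} recovers the radius $\arcsin(1/\sqrt n)$ of \cite{GKP}. If $\{P=0\}$ is smooth, then by Gray's formula \cite{Gray} its tube of small radius $r$ has measure $1-(1-n\sin^2r)^k$. Thus (\ref{main}) is an equality for small $r$. The same computation for the double covering branched along a smooth hypersurface of degree $2k+2$ gives equality in Corollary~\ref{Fano} for small $r$.}
\end{remark}

\begin{remark}
{\rm For $k=1$ our radii are smaller than those of \cite{BE} and \cite{BKN}; the new content is the case $k\ge2$. The infimum of $(k+1)\sin^2b(f)$ over self-maps of all degrees lies between $1/2$ and $1$, and we have not determined it. We also do not know whether the factors $\log M$ in Theorem~\ref{Trans} are needed.}
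\end{remark}

\end{document}
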